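\documentclass[reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amssymb,mathrsfs}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bC}{\mathbf C}
\newcommand{\sL}{\mathscr L}
\newcommand{\sM}{\mathscr M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fp}{\mathfrak p}
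\newcommand{\sn}{\mathsf n}
\newcommand{\eps}{\varepsilon}
\newcommand{\dif}{\,\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\Wick}[1]{\mathopen{:}#1\mathclose{:}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\sz}[1]{[\![#1]\!]}
\allowdisplaybreaks

\begin{document}

\title[Perturbation theory of $\Phi^4_2$ at large order]{Perturbation theory of $\Phi^4_2$ at large order: the exact size of the remainder for all couplings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the exact asymptotics, as the truncation order $N$ tends to infinity, of the remainder in the perturbative expansion of the $k$-point functions of the $\Phi^4_2$ model on the plane. The formula is uniform in the coupling constant $\lambda\in(0,\infty)$ and in the infinite volume state, and its constants are expressed through the ground state of $-\Delta Q+Q=Q^3$. It gives the optimal form of a remainder bound of Shen, Zhu and Zhu, proves the Lipatov formula for the coefficients including its prefactor, and identifies the error of optimal truncation. We use stochastic quantization to pass to a torus of side proportional to $N$, and apply Laplace's method there.
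\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Many predictions of quantum field theory are obtained by expanding correlation functions in a coupling constant and keeping finitely many terms. Such expansions usually diverge, so their value depends on the size of the part that is discarded. The aim of this paper is to compute this size for the $\Phi^4$ model on the plane, formally
\[
\dif\nu\propto\exp\Big(-\frac\lambda4\int_{\R^2}\Wick{\Phi(x)^4}\dif x\Big)\dif\mu ,
\]
where $\mu$ is the Gaussian free field with covariance $C=(1-\Delta)^{-1}$. For this model divergence was established by Jaffe \cite{Jaf}.

A one-dimensional integral shows what to expect. By Taylor's formula, for $n\ge1$,
\begin{equation}\label{e:taylor}
e^{-y}=\sum_{j<n}\frac{(-y)^j}{j!}+\frac{(-y)^n}{n!}\,e_n(y),\qquad e_n(y)=n\int_0^1(1-t)^{n-1}e^{-ty}\dif t .
\end{equation}
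Here $0<e_n(y)\le\max(1,e^{-y})$, and $e_n(ny)\to1/(1+y)$ uniformly in $y\ge0$. Expand $\int_\R e^{-x^2/2-\lambda x^4/4}\dif x$ in $\lambda$ and stop before order $N$. The error, divided by the first omitted term, is the average of $e_N(\lambda x^4/4)$ against the weight $x^{4N}e^{-x^2/2}$. This weight concentrates at $x^2=4N$, so the ratio is close to $1/(1+4\lambda N)$. Factors of this kind are classical in asymptotic analysis \cite{Din}.

For $\Phi^4_2$ in infinite volume, Dimock \cite{Dim} proved that the expansion is asymptotic, and Bovier--Felder \cite{BF} gave a proof by skeleton inequalities. Eckmann--Magnen--S\'en\'eor \cite{EMS} proved Borel summability at weak coupling; see \cite{RW,Riv} for recent work in finite volume. That theory bounds the $N$-th remainder by $K^NN!\lambda^N$ for small $\lambda$, with an unspecified $K$. Shen--Zhu--Zhu \cite{SZZ} combined SPDE estimates with integration by parts to treat every $\lambda>0$. Their Theorem 1.1 bounds the remainder by $K_N(1+\lambda^{4k+12N})\lambda^N$ for the $k$-point function, with no control of $K_N$.

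For the coefficients there is a precise prediction. Following Bender--Wu \cite{BW}, Lipatov \cite{Lip} and Br\'ezin--Le Guillou--Zinn-Justin \cite{BLZ} argued that they behave like $c\,(-A)^{-N}N^bN!$, where $A$ is the action of an instanton and $b,c$ come from the fluctuations around it. The formal computation for $\Phi^4_2$ is due to Br\'ezin--Parisi \cite{BP}; see also \cite{MPR}. The complete formula was proved for the anharmonic oscillator by Harrell--Simon \cite{HS}. In field theory, Spencer \cite{Spe} justified the exponential rate on the lattice, Breen \cite{Bre} for the pressure of $\Phi^4_2$, and Magnen--Rivasseau \cite{MR} for $\Phi^4_3$ (see also \cite{FR}). These results give the radius of convergence of the Borel transform. To our knowledge $b$ and $c$ have not been obtained rigorously for $\Phi^4_2$, and for the remainder even the exponential rate has not been identified.

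We describe infinite volume states through the equation
\begin{equation}\label{e:spde}
\sL\Phi=-\lambda\Wick{\Phi^3}+\sqrt2\,\xi,\qquad\sL=\partial_t-\Delta+1,
\end{equation}
with $\xi$ a space-time white noise. Let $\sM_\lambda$ be the set of probability measures $\nu$ on $\mathcal S'(\R^2)$ for which \eqref{e:spde} has a solution, in the sense of Section \ref{s:spde}, with law $\nu$ at all positive times. It contains all invariant measures of the dynamics constructed in \cite{MW,BDW}. In particular, by \cite[Theorem 2.5]{SZZ}, it contains the limits of lattice measures considered there.\footnote{In \cite{SZZ} the covariance is $\frac12(m-\Delta)^{-1}$. Their field is $2^{-1/2}\Phi(\sqrt m\,\cdot)$ and their coupling constant is $4m\lambda$.} We take $k$ even, since the odd correlations of these limits vanish. For $\nu\in\sM_\lambda$ let $S^{\nu,k}_\lambda$ be the $k$-point function, and define $R_N^{\nu,k}$ by
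\begin{equation}\label{e:defR}
S_\lambda^{\nu,k}=\sum_{n=0}^{N-1}\frac{\lambda^n}{n!}F_n^k+\lambda^NR_N^{\nu,k},
\end{equation}
where $F_n^k$ is the usual sum of Feynman graphs, recalled in Section \ref{s:graphs}.

Fix $p\in(1,2]$. Let $\cT$ be the set of smooth functions $f$ that are supported in some ball of radius one and satisfy $\|f\|_{L^p}\le1$. For a distribution $T$ on $\R^{2k}$ set
\[
\|T\|_*=\sup\{|\la T,f_1\otimes\dots\otimes f_k\ra|:\ f_1,\dots,f_k\in\cT\}.
\]
Expanding localized test functions in Fourier series shows that this norm controls $\la T,\varphi\ra$ for every $\varphi\in\mathcal S(\R^{2k})$. It also controls the unweighted Besov--H\"older norm of order $-2k(1-1/p)$.

Let $Q$ be the positive radial solution in $H^1(\R^2)$ of $-\Delta Q+Q=Q^3$. The operator $\cK=3QCQ$ on $L^2(\R^2)$ is Hilbert--Schmidt, and its eigenvalues satisfy $\sigma_0=3$, $\sigma_1=\sigma_2=1>\sigma_3\ge\sigma_4\ge\dots\ge0$ (see Appendix \ref{s:app}). Define
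\[
A=\frac14\int Q^4,\qquad\gamma=3\int Q^2(\partial_1Q)^2,\qquad
\mathcal D=2e^5\prod_{j\ge3}(1-\sigma_j)e^{\sigma_j},\qquad
\fc=\frac{\gamma}{2\pi^2A\sqrt{\mathcal D}},
\]
and
\[
\cQ_k(x_1,\dots,x_k)=\int_{\R^2}\prod_{i=1}^kQ(x_i-z)\dif z,\qquad
W_N=\frac{N!}{A^N}\Big(\frac NA\Big)^{k/2}.
\]

\begin{theorem}\label{th:main}
Let $k\ge2$ be even. Then
\begin{equation}\label{e:main}
\lim_{N\to\infty}\ \sup_{\lambda>0}\ \sup_{\nu\in\sM_\lambda}
\Big\|(-1)^N\,\frac{1+\lambda N/A}{W_N}\,R_N^{\nu,k}-\fc\,\cQ_k\Big\|_*=0 .
\end{equation}
Moreover $\|R_1^{\nu,k}\|_*\lesssim1$, and
\begin{equation}\label{e:bound}
\|R_N^{\nu,k}\|_*\lesssim\frac{N^{k/2}\,N!}{A^N\,(1+\lambda N)}\qquad\text{for all }N\ge2,
\end{equation}
with constants independent of $N$, $\lambda$ and $\nu$.
\end{theorem}

By \eqref{e:main}, the bound \eqref{e:bound} is attained up to a constant factor for all large $N$, simultaneously for all $\lambda$ and $\nu$. Its dependence on $N$ and on $\lambda$ is therefore optimal. The sign of the remainder is also determined. If $\la\cQ_k,\varphi\ra\neq0$, then beyond an order that does not depend on $\lambda$ or $\nu$, any two consecutive partial sums enclose $\la S^{\nu,k}_\lambda,\varphi\ra$.

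Our second result is the Lipatov formula. Let $\sum_n\fp_n\lambda^n$ be the perturbation series of the pressure, that is, of the logarithm of the partition function per unit volume.

\begin{theorem}\label{th:coef}
Let $k\ge2$ be even. As $N\to\infty$,
\[
\Big\|\frac{(-1)^N}{W_N}\,\frac{F_N^k}{N!}-\fc\,\cQ_k\Big\|_*\to0,
\qquad\qquad
\fp_N=(-1)^N\frac{N!}{A^N}\,\big(\fc+o(1)\big).
\]
\end{theorem}

\begin{corollary}\label{cor:opt}
Let $k\ge2$ be even and let $\varphi\in\mathcal S(\R^{2k})$ satisfy $\la\cQ_k,\varphi\ra\ne0$. As $\lambda\downarrow0$, uniformly in $\nu\in\sM_\lambda$,
\[
\min_{N\ge1}\Big|\Big\la S^{\nu,k}_\lambda-\sum_{n<N}\frac{\lambda^n}{n!}F_n^k,\varphi\Big\ra\Big|
\sim\fc\sqrt{\frac{\pi A}2}\;|\la\cQ_k,\varphi\ra|\;\lambda^{-(k+1)/2}e^{-A/\lambda}.
\]
\end{corollary}

\begin{remark}
The constant $\fc$ agrees with the formal result \cite[(53), (56)]{MPR}. Numerically $A\approx5.85$, and the determinant computed in \cite{MPR} gives $\fc\approx0.0219$. The eighth coefficient computed in \cite{SSV} gives $\fp_8A^8/8!\approx0.0224$. No numerical value is used in the proofs.
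\end{remark}

The main case is $\lambda N\asymp1$, where the quantity to be computed is exponentially small in $N$. In Section \ref{s:spde} we use \eqref{e:spde} to replace the plane by a torus of side $L$, at the price of an error $e^{-cL}$. This forces $L$ to be a large multiple of $N$. Laplace's method on such a torus produces one instanton, and also a bulk factor $e^\beta$ with $\beta\asymp(L/N)^2$. In Section \ref{s:ibp} we show that the bulk factor cancels on division by the partition function, and we reach all other values of $\lambda N$ by a recursion in $N$. The Laplace asymptotics are proved in Section \ref{s:laplace}.

Several tools come from earlier work. The first integration by parts is that of \cite{SZZ}. The local a priori bound is of the kind proved by Moinat--Weber \cite{MoW}, and solutions driven by a common noise are compared in \cite{BDW,DHYZ}. Spencer and Breen \cite{Spe,Bre} already read the coefficients as moments of the interaction. The isoperimetric treatment of Wiener chaos is due to Borell and Ledoux \cite{Bor,Led}, and our partition of unity is a version of the physicists' collective coordinates. For Laplace's method in related settings see \cite{ER,FK,GST,SS}.

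We do not obtain the corrections in powers of $1/N$ predicted in \cite{MPR}. We also do not treat $\Phi^4_3$, where the interaction is no longer a random variable under the free field.

\section{Localization via SPDEs}\label{s:spde}

In this section we bound the moments of $\nu\in\sM_\lambda$ and compare $\nu$ with a periodic measure. Throughout the paper constants may depend on $k$ and $p$, and $c,K$ are positive constants that may change from line to line.

For $L\in\mathbb N$ let $\T_L=(\R/L\mathbb Z)^2$. Let $C_L$ be the periodization of $C$, and let $\phi$ be the Gaussian field on $\T_L$ with covariance $C_L$. Wick powers on $\T_L$ refer to $C_L$. For $f=(f_1,\dots,f_k)$ set
\[
V=\frac14\int_{\T_L}\Wick{\phi^4},\qquad\cZ(\lambda)=\E e^{-\lambda V},\qquad
S_L^k(\lambda;f)=\frac1{\cZ(\lambda)}\E\Big[e^{-\lambda V}\prod_{i=1}^k\phi(f_i)\Big].
\]
The measure $\nu_L$ with density $e^{-\lambda V}/\cZ(\lambda)$ is invariant for \eqref{e:spde} on $\T_L$, see \cite{DD}. We abbreviate $\la T,f_1\otimes\dots\otimes f_k\ra$ to $\la T,f\ra$.

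Let $\bC^\alpha=B^\alpha_{\infty,\infty}(\R^2)$. Take $\xi$ to be defined for all real times, and let $Z$ be the stationary solution of $\sL Z=\sqrt2\xi$. A solution of \eqref{e:spde} is a process $\Phi=Z+Y$ with $Y\in C((0,\infty);\bC^{1/2}_{\rm loc})$ and
\begin{equation}\label{e:Y}
\sL Y=-\lambda\big(Y^3+3Y^2Z+3Y\Wick{Z^2}+\Wick{Z^3}\big)
\end{equation}
in the sense of distributions. The products are defined by the bound $\|uv\|_{\bC^{-1/4}}\lesssim\|u\|_{\bC^{1/3}}\|v\|_{\bC^{-1/4}}$.

Fix a smooth $\chi$ equal to $1$ on $B(0,1)$ and supported in $B(0,2)$. Write $\|u\|_{\alpha,x}=\|\chi(\cdot-x)u\|_{\bC^\alpha}$, and $\|u\|_{\alpha,\cR}=\sup_{(t,x)\in\cR}\|u(t)\|_{\alpha,x}$ for a space-time set $\cR$. Let $Z_\delta$ be a spatial mollification of $Z$ at scale $\delta\in(0,\frac12)$; its variance is $c_\delta\lesssim\log(1/\delta)$. We use the standard Gaussian estimates (see \cite{DD,MW}): there is $\theta\in(0,1)$ such that for $\kappa>0$, $j\le3$, $r\ge2$ and every unit cube $\cR$,
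\begin{equation}\label{e:gauss}
\big\|\,\|\Wick{Z^j}\|_{-\kappa,\cR}\big\|_{L^r(\bP)}\lesssim_\kappa r^{j/2},\qquad
\big\|\,\|\Wick{Z^j}-\Wick{Z_\delta^j}\|_{-1/4,\cR}\big\|_{L^r(\bP)}\lesssim r^{j/2}\delta^\theta .
\end{equation}
They hold on the plane and, uniformly in $L$, on $\T_L$.

The next lemma is a crude form of the bounds in \cite{MoW,BDW}. We include a proof by the rescaling method of \cite{PQS}.

\begin{lemma}\label{lem:apriori}
Let $\cR=[0,1]\times B(0,4)$, and let $v\in C([0,1];\bC^{1/2}_{\rm loc})$ solve
\[
\sL v=-v^3-3v^2Z_1-3vZ_2-Z_3
\]
in $\cR$. Put $\mathsf z=1+\max_j\|Z_j\|_{-1/4,\cR}^{1/j}$. Then $|v(1,0)|\lesssim\mathsf z^2$ and $\|v(1)\|_{1/2,0}\lesssim\mathsf z^3$.
\end{lemma}

\begin{proof}
For $M\ge\mathsf z^2$ the function $u(t,x)=M^{-1}v(t_0+t/M^2,x_0+x/M)$ solves
\[
(\partial_t-\Delta+M^{-2})u=-u^3-3u^2Z_1'-3uZ_2'-Z_3',
\]
where the local $\bC^{-1/4}$ norms of $Z_j'$ are $\lesssim M^{1/4-j}\mathsf z^j\le M^{-1/4}$. Let $\mathcal P_r=[-r^2,0]\times B(0,r)$, and suppose that $|u|\le2$ on $\mathcal P_2$. Let $\mathsf h(r)$ be the supremum in time of the spatial $\frac12$-H\"older norm of $u$ on $\mathcal P_r$. By interpolation, the spatial $\frac13$-H\"older norms of $u$ and $u^2$ on $\mathcal P_r$ are $\lesssim1+\mathsf h(r)^{2/3}$. For $1\le r<r'\le2$, the interior Schauder estimate therefore bounds the parabolic $\frac12$-H\"older norm of $u$ on $\mathcal P_r$, and in particular $\mathsf h(r)$, by
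\[
K(r'-r)^{-K}\big(1+\mathsf h(r')^{2/3}\big)\le\tfrac12\mathsf h(r')+K'(r'-r)^{-3K}.
\]
Iteration in $r$ shows that this norm on $\mathcal P_1$ is bounded by a universal constant.

Let $d(t,x)=\min(\sqrt t,4-|x|)$. We claim that $\sup_\cR d|v|\lesssim\mathsf z^2$. If not, there are solutions with $\sup d|v|\ge n\mathsf z^2$ for every $n$. Rescale at a maximum point $(t_0,x_0)$ of $d|v|$, with $M=|v(t_0,x_0)|\ge n\mathsf z^2$. Then $|u(0,0)|=1$ and $|u|\le2$ on $\mathcal P_{n/2}$. By the H\"older bound a subsequence converges locally uniformly to a bounded solution of $(\partial_t-\Delta)u=-u^3$ on $(-\infty,0]\times\R^2$. Comparison with $\dot y=-y^3$ gives $u=0$, a contradiction. This proves the claim. The bound on $\|v(1)\|_{1/2,0}$ follows from the first paragraph with $M=K\mathsf z^2$.
\end{proof}

Applying the lemma to $v=\sqrt\lambda\,Y$ gives, for $\lambda\le1$ and $t\ge2$, on the plane or on $\T_L$,
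\begin{equation}\label{e:Ybound}
\|Y(t)\|_{1/2,x}\lesssim\lambda^{-1/2}\Big(1+\max_{j\le3}\|\Wick{Z^j}\|^{1/j}_{-1/4,[t-1,t]\times B(x,4)}\Big)^3 .
\end{equation}

\begin{corollary}\label{cor:mom}
For $r<\infty$, $\lambda>0$, $\nu\in\sM_\lambda$ and $f\in\cT$,
\[
\|\Phi(f)\|_{L^r(\nu)}\lesssim_r\lambda^{-1/2}+\log(2+\lambda).
\]
For $\lambda\le1$ the same holds for $\nu_L$, uniformly in $L$.
\end{corollary}

\begin{proof}
Note that $\|f\|_{L^1}+\|f\|_{H^{-1}}\lesssim1$. For $\lambda\le1$ use \eqref{e:gauss} and \eqref{e:Ybound}. For $\lambda>1$ let $\tilde\Phi(t,x)=\Phi(t/\lambda,x/\sqrt\lambda)$. After changing its mass and its Wick ordering back to those of $C$, this field solves
\[
\sL\tilde\Phi=-\Wick{\tilde\Phi^3}+3\mathsf b\,\tilde\Phi+\sqrt2\,\tilde\xi,\qquad
3\mathsf b=1-\frac1\lambda+\frac3{4\pi}\log\lambda,
\]
with a white noise $\tilde\xi$. Write $\tilde\Phi=\tilde Z+\tilde Y$ accordingly. Lemma \ref{lem:apriori} applies to $\tilde Y$ with $Z_1=\tilde Z$, $Z_2=\Wick{\tilde Z^2}-\mathsf b$ and $Z_3=\Wick{\tilde Z^3}-3\mathsf b\tilde Z$. It gives $\|\tilde Y(2,x)\|_{L^r(\bP)}\lesssim1+\mathsf b$ for all $x$. Finally, the Gaussian field $\tilde Z(2,\sqrt\lambda\,\cdot)$ has covariance $(\lambda-\Delta)^{-1}\le C$.
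\end{proof}

Since the supports of the test functions may be far apart, we move them to a torus as follows. Let $f_i\in\cT$ be supported in $B(x_i,1)$, let $\ell$ be a large integer, and let $L=4k^2\ell$. The set $O=\bigcup_iB(x_i,\ell)$ has at most $k$ components, each of diameter at most $2k\ell$. Hence there is an injective map $\iota:O\to\T_L$ that is a translation on each component. We call $f'=(f_i\circ\iota^{-1})_{i\le k}$ an \emph{$\ell$-folding} of $f$.

\begin{proposition}\label{pr:loc}
Let $\ell$ be large, $\ell^{-2}\le\lambda\le\ell^{-1/2}$ and $\nu\in\sM_\lambda$. If $f'$ is an $\ell$-folding of $f\in\cT^k$, then
\[
|\la S^{\nu,k}_\lambda,f\ra-S_L^k(\lambda;f')|\lesssim e^{-\ell/40}.
\]
\end{proposition}

\begin{proof}
Let $\Phi=Z+Y$ be a solution with law $\nu$ at positive times. Define a white noise $\xi'$ on $\R\times\T_L$ by transporting $\xi$ to $\R\times\iota(O)$ and using an independent noise elsewhere. Let $\Phi'=Z'+Y'$ be the solution driven by $\xi'$, with an independent initial value of law $\nu_L$. Put $T=\ell+3$. We show that for each $i$, outside an event of probability $\lesssim e^{-\ell}$,
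\begin{equation}\label{e:close}
|\Phi(T)(f_i)-\Phi'(T)(f_i')|\lesssim e^{-\ell/30}.
\end{equation}
The proposition then follows from Corollary \ref{cor:mom} and H\"older's inequality. After translations we may assume that $x_i=0$ and that $\xi=\xi'$ on $\R\times B(0,\ell)$.

\textbf{Step 1. The equation for the difference.}
Choose $\delta=\ell^{-22/\theta}$ and $\kappa=\theta/22$, so that $\delta^{-\kappa}=\ell$. By \eqref{e:gauss} and a union bound, outside an event of probability $\lesssim\ell^3e^{-c\ell^2}$ we have for $j\le3$, on $[1,T]\times B(0,\ell)$,
\[
\|\Wick{Z^j}\|_{-\kappa}+\|\Wick{Z'^j}\|_{-\kappa}\le\ell^j,\qquad
\|\Wick{Z^j}-\Wick{Z_\delta^j}\|_{-1/4}\le\ell^{j-22}.
\]
We assume these bounds and work in $\cR=[2,T]\times B(0,2\ell/3)$. As $\sL(Z'-Z)=0$ on $\R\times B(0,\ell)$, interior regularity gives $\|Z'-Z\|_{1/2,\cR}\lesssim\ell$. Set $\bar Y=\Phi'-Z$. By \eqref{e:Ybound},
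\[
\|Y\|_{1/2,\cR}+\|\bar Y\|_{1/2,\cR}\lesssim\ell^4 .
\]
In $\cR$ the function $\bar Y$ solves \eqref{e:Y} with the extra term $3\lambda\mathsf c_L\Phi'$, where $\mathsf c_L=\sum_{a\in\mathbb Z^2\setminus0}C(aL)\lesssim e^{-L/2}$ is the difference of the Wick constants. Thus $D=\Phi-\Phi'=Y-\bar Y$ satisfies
\[
\sL D=-(P_1+P_2)D-3\lambda\mathsf c_L\Phi',
\]
where, with $a=Y+Z_\delta$ and $\bar a=\bar Y+Z_\delta$,
\[
P_1=\lambda(a^2+a\bar a+\bar a^2-3c_\delta),\qquad
P_2=3\lambda\big((Y+\bar Y)(Z-Z_\delta)+\Wick{Z^2}-\Wick{Z_\delta^2}\big).
\]
Since $a^2+a\bar a+\bar a^2\ge0$, $|Z_\delta|\lesssim\ell^2$ and $\lambda c_\delta\lesssim\ell^{-1/2}\log\ell$, for large $\ell$ we have in $\cR$
\begin{equation}\label{e:P}
-\tfrac12\le P_1\lesssim\ell^8,\qquad\|P_2\|_{-1/4}\lesssim\ell^{-17}.
\end{equation}

\textbf{Step 2. A weighted estimate.}
Let $\psi$ be a cutoff with uniformly bounded derivatives, supported in $\{t>2,\ |x|<\ell/2\}$ and equal to $1$ on $\{t\ge3,\ |x|\le\ell/2-1\}$. Then $u=\psi D$ vanishes at $t=2$ and solves
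\[
\sL u=-P_1u-P_2u+F,\qquad F=D(\partial_t+\Delta)\psi-2\nabla\cdot(D\nabla\psi)-3\lambda\mathsf c_L\psi\Phi' .
\]
We may set $P_1=0$ outside $\cR$. Let $\varrho(t,x)=e^{-(T-t+|x|)/10}$ and $\tn u_\alpha=\sup_{2\le t\le T,\,x}\varrho(t,x)\|u(t)\|_{\alpha,x}$. The weight is $\lesssim e^{-\ell/20}$ where the derivatives of $\psi$ do not vanish, so $\tn F_{-1}\lesssim\ell^4e^{-\ell/20}$.

The heat kernel at time $s$ integrates $e^{|y|/10}$ to $O(e^{s/50})$, and the weight in time costs a factor $e^{s/10}$. A mass $\frac12$ compensates for both. Hence the Schauder estimate holds in the weighted norms, uniformly in $T$. In particular, the solution of $\sL u_1=F-P_2u$ with $u_1(2)=0$ satisfies $\tn{u_1}_{1/2}\lesssim\tn{F-P_2u}_{-1}$. The function $u_2=u-u_1$ solves $(\sL+P_1)u_2=-P_1u_1$. By \eqref{e:P} and the maximum principle,
\[
|u_2(t)|\le\int_2^te^{(t-s)(\Delta-1/2)}|P_1u_1|(s)\dif s .
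\]
Therefore $\sup\varrho|u|\lesssim\ell^8\tn{F-P_2u}_{-1}$. A second use of the Schauder estimate gives
\[
\tn u_{1/2}\lesssim\ell^{16}\tn{F-P_2u}_{-1}\lesssim\ell^{20}e^{-\ell/20}+\ell^{-1}\tn u_{1/2}.
\]
The last term is finite and can be absorbed. Since $\varrho(T,0)=1$, this proves \eqref{e:close}.
\end{proof}

\section{Graphs and integration by parts}\label{s:ibp}

In this section we derive the main theorems from two estimates on the torus, Lemma \ref{lem:crude} and Proposition \ref{pr:laplace}.

\subsection{Comparison of the coefficients}\label{s:graphs}
Take $n$ internal vertices with four legs each and $k$ external vertices with one leg each. Consider the pairings $G$ of the legs that have no self-loop and connect every internal vertex to an external one. Let $I_G$ be the product of the factors $C(x_u-x_v)$ over the edges of $G$, integrated over the internal vertices. Then $F_n^k=(-\frac14)^n\sum_GI_G$. Similarly $\fp_n=\frac1{n!}(-\frac14)^n\sum_GI_G$, where now $k=0$, the graph is connected, and one vertex is fixed at the origin. Note that $\fp_1=0$.

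Define $F^k_{n,L}$ and $\fp_{n,L}$ in the same way on $\T_L$. By Wick's theorem, $\la F^k_{n,L},f\ra/n!$ and $L^2\fp_{n,L}$ are the Taylor coefficients at $0$ of $S_L^k(\cdot\,;f)$ and $\log\cZ$. Since $C_L>0$, we have $(-1)^n\fp_{n,L}\ge0$.

\begin{lemma}\label{lem:graph}
There is a constant $B$ such that, for all $n$ and $L\ge4$,
\[
\|F_n^k\|_*\le B^{n+1}n!^2,\qquad|\fp_n-\fp_{n,L}|\le B^{n+1}n!\,e^{-L/8}.
\]
Moreover, if $f'$ is an $\ell$-folding of $f\in\cT^k$, then
\[
|\la F_n^k,f\ra-\la F_{n,L}^k,f'\ra|\le B^{n+1}n!^2e^{-\ell/4}.
\]
\end{lemma}

\begin{proof}
There are at most $(4n+k-1)!!\le K^{n+1}n!^2$ pairings, so it suffices to consider one graph. Let $\tilde C(x)=C(x)e^{|x|/4}$ on the plane, and let $\tilde C$ be the periodization of this function on the torus. For unit squares $\square,\square'$ and $f_i\in\cT$ supported in $B(x_i,1)$,
\[
\|\tilde C(x-y)\|_{L^4(\square\times\square')}\lesssim e^{-\operatorname{dist}(\square,\square')/2},\qquad
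(\tilde C*|f_i|)(y)\lesssim e^{-\operatorname{dist}(y,x_i)/2}.
\]
Replace $C$ by $\tilde C$ and $f_i$ by $|f_i|$. Integrate the external vertices, and restrict each internal vertex to a unit square. Each remaining variable occurs in four factors, so the generalized H\"older inequality \cite{Fin} bounds the integral by the product of the $L^4$ norms of the factors. Summing over the squares along a spanning forest rooted at the external vertices, or at the fixed vertex if $k=0$, we obtain the bound $K^{n+1}$. This proves the first estimate.

On both spaces, $I_G$ is an integral over drawings of $G$ with straight edges. On the torus the sum defining $C_L$ is the sum over the segments that join two given points. A drawing of total length less than $\ell-1$, with external vertices in the supports of the test functions, stays in $O$, respectively $\iota(O)$. The map $\iota$ matches these drawings and preserves their weights. By the bound for $\tilde C$, the other drawings contribute at most $K^{n+1}e^{-(\ell-1)/4}$. For $\fp_n$ one matches the drawings of total length less than $L/2$.
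\end{proof}

\subsection{The remainder on a torus}
From now on $L$ is large. Let $f_1,\dots,f_k\in\cT$ be regarded as functions on $\T_L$, put $\hat f=C_L*f_1$, and let $\tau_zu=u(\cdot-z)$. Gaussian integration by parts and translation invariance give
\begin{equation}\label{e:ibp}
S_L^k(\lambda;f)=\sum_{i=2}^k\la\hat f,f_i\ra\,S_L^{k-2}\big(\lambda;(f_j)_{j\ne1,i}\big)-\lambda\Psi(\lambda),
\end{equation}
where $S_L^0=1$,
\begin{equation}\label{e:Psi}
\Psi=\cN/\cZ,\qquad\cN(\lambda)=L^{-2}\,\E[Xe^{-\lambda V}],
\end{equation}
and
\begin{equation}\label{e:X}
X(\phi)=\int_{\T_L}\Wick{\phi^3}(\tau_z\hat f)\prod_{i=2}^k\phi(\tau_zf_i)\dif z .
\end{equation}

Let $q=\chi(8\,\cdot/L)\,Q$, where we take $\chi$ radial. This function is supported in $B(0,L/4)$, and we view it on $\T_L$. Write $q_z=\tau_zq$ and $\|h\|^2=\int(|\nabla h|^2+h^2)$. Since $Q$ and its derivatives decay exponentially,
\begin{equation}\label{e:q}
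\big|\|q\|^2-4A\big|+\Big|\int q^4-4A\Big|+\|(1-\Delta)q-q^3\|_{L^2\cap L^\infty}\lesssim e^{-cL}.
\end{equation}
The classical value of $X$ at $q$ is
\[
\bar X=\int_{\T_L}\la q_z^3,\hat f\ra\prod_{i=2}^k\la q_z,f_i\ra\dif z .
\]
To treat the pressure we also allow the choice $X=V$ in \eqref{e:Psi}, with $k=2$ and $\bar X=\frac14\int q^4$. In both cases $X$ is invariant under translations and under $\phi\mapsto-\phi$.

\begin{lemma}\label{lem:X}
In both cases $|\bar X|\lesssim1$, $\|X\|_{L^2(\bP)}\lesssim L^{k/2}$, and for $s\ge1$
\[
\|s^{-k-2}X(sq+\phi)-\bar X\|_{L^2(\bP)}\lesssim s^{-1}+s^{-k-2}L^{k/2}.
\]
If \eqref{e:X} is formed with an $\ell$-folding of $f\in\cT^k$, then $\bar X=\la\cQ_k,f\ra+O(e^{-c\ell})$.
\end{lemma}

\begin{proof}
We have $\|\Wick{\phi^j}(u)\|_{L^r(\bP)}\lesssim_r\|u\|_{L^2}$ for $1\le j\le4$, which settles the case $X=V$. For \eqref{e:X}, each factor is bounded in every $L^r(\bP)$, so $\|X\|_{L^2(\bP)}\lesssim L^2$. This suffices if $k\ge4$. If $k=2$, every pairing in $\E X^2$ has at least two edges between the two cubic vertices, and the edges at the other vertices give bounded factors. Hence
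\[
\E X^2\lesssim L^2\|\hat f\|_{L^1}^2\int(C_L^2+C_L^3)\lesssim L^2 .
\]
Next expand $X(sq+\phi)$ in powers of $s$. The extreme terms are $s^{k+2}\bar X$ and $X(\phi)$. In every other term some factor contains $q$, and its $L^r(\bP)$ norm decays exponentially in the distance of $z$ from a fixed point. The coefficients of these terms are thus bounded in $L^2(\bP)$.

For the last claim, we may restrict $z$ to distance at most $\ell/4$ from the centre of the support of the first test function. By \eqref{e:q} we may also replace $q_z$ and $C_L*q_z^3$ by $\one_{B(z,\ell/4)}\tau_zQ$. The error is $O(e^{-c\ell})$, and the same truncations can be made in $\la\cQ_k,f\ra$. The truncated expressions are equal, because $\iota$ is injective and is a translation on $B(x_1,\ell)$.
\end{proof}

For a smooth function $H$ on $[0,\infty)$ with Taylor coefficients $H_j$ at $0$, define
\[
R_n[H](\lambda)=\lambda^{-n}\Big(H(\lambda)-\sum_{j<n}H_j\lambda^j\Big),\qquad R_n[H](0)=H_n .
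\]
Let $w_n=n!A^{-n}$. We consider sequences of parameters with $\lambda\ge0$ and
\begin{equation}\label{e:regime}
n\to\infty,\qquad L/n\to\vartheta\in(0,\infty),\qquad\lambda n/A\to u\in[0,\infty),
\end{equation}
and we put $\beta=\fp_2A^2\vartheta^2$. The test functions may vary along the sequence. By passing to subsequences, statements proved under \eqref{e:regime} hold uniformly in the test functions and for $(L/n,\lambda n)$ in compact subsets of $(0,\infty)\times[0,\infty)$.

\begin{lemma}\label{lem:crude}
For $r\ge2$ we have $\|V\|_{L^r(\bP)}\lesssim L\sqrt r+r^2$. For each $s>0$ we have $1\le\cZ(\lambda)\lesssim_s1$ when $L$ is large and $0\le\lambda\le s/L$.
\end{lemma}

\begin{proposition}\label{pr:laplace}
Under \eqref{e:regime},
\[
R_n[\cZ](\lambda)=(-1)^nL^2w_n\Big(\frac{\fc\,e^\beta}{1+u}+o(1)\Big),\qquad
R_n[\cN](\lambda)=(-1)^nw_n\Big(\frac nA\Big)^{\frac k2+1}\Big(\frac{\fc\,e^\beta}{1+u}\bar X+o(1)\Big).
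\]
\end{proposition}

Both statements are proved in Section \ref{s:laplace}. We now show that $e^\beta$ disappears from the quotient.

\begin{theorem}\label{th:torus}
Under \eqref{e:regime},
\[
R_n[\Psi](\lambda)=(-1)^nw_n\Big(\frac nA\Big)^{\frac k2+1}\Big(\frac{\fc\,\bar X}{1+u}+o(1)\Big).
\]
Consequently, with $X$ given by \eqref{e:X},
\[
R_n[S_L^k(\cdot\,;f)](\lambda)=(-1)^nW_n\Big(\frac{\fc\,\bar X}{1+u}+o(1)\Big).
\]
\end{theorem}

\begin{proof}
Let $a_j$ be the Taylor coefficients of $1/\cZ$. We apply the product rule
\[
R_n[HH']=\sum_{j<n}H_jR_{n-j}[H']+R_n[H]\,H'
\]
to $H=1/\cZ$ and to the function $H'=\cN-\Psi(\lambda)\cZ$, which vanishes at $\lambda$. This gives
\begin{equation}\label{e:div}
R_n[\Psi](\lambda)=\sum_{j=0}^{n-1}a_jT_{n-j},\qquad T_m=R_m[\cN](\lambda)-\Psi(\lambda)R_m[\cZ](\lambda).
\end{equation}

\textbf{Step 1. Bounds on the terms.}
The coefficients of $\log\cZ$ alternate in sign. Comparing the formal series $\exp(-\log\cZ)$ and $\exp(\log\cZ)$, we get $|a_j|\le\E V^j/j!$. Lemmas \ref{lem:X} and \ref{lem:crude} give $|\Psi(\lambda)|\lesssim n^{k/2-2}$. By \eqref{e:taylor},
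\[
T_m=\frac{(-1)^m}{m!}\E\big[(L^{-2}X-\Psi(\lambda))V^me_m(\lambda V)\big].
\]
H\"older's inequality with exponents $2,4,4$ and Lemma \ref{lem:crude} now give, for all $m\ge1$,
\begin{equation}\label{e:small}
|a_m|\le\mathsf m_m,\qquad|T_m|\lesssim n^{k/2-2}\,\mathsf m_m,\qquad
\mathsf m_m=\Big(K_1\Big(\frac L{\sqrt m}+m\Big)\Big)^m,
\end{equation}
with an absolute constant $K_1$. Fix $\eps\in(0,\frac13)$ with $eAK_1\eps\le\frac12$. Since $w_{n-m}/w_n\le(eA/n)^m$,
\begin{equation}\label{e:sum}
\mathsf m_m\,\frac{w_{n-m}}{w_n}\le\Big(\frac K{\sqrt m}+\frac12\Big)^m\qquad\text{for }1\le m\le\eps n,
\end{equation}
and the right side is summable in $m$. For $\eps n\le m\le n$, Proposition \ref{pr:laplace} applies uniformly and gives
\begin{equation}\label{e:large}
|a_m|\lesssim n^2w_m,\qquad|T_m|\lesssim n^{k/2+1}w_m .
\end{equation}

\textbf{Step 2. Summation.}
By \eqref{e:small}--\eqref{e:large}, the terms of \eqref{e:div} with $n-j\le\eps n$ add up to $O(n^{k/2}w_n)$. The terms with $\eps n<j<n-\eps n$ are exponentially small compared with $w_n$, by \eqref{e:large} and the identity $w_jw_{n-j}=w_n/\binom nj$. Both groups are negligible.

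After division by $n^{k/2+1}w_n$, the terms with $j\le\eps n$ are dominated by the summable sequence in \eqref{e:sum}. For fixed $j$, Proposition \ref{pr:laplace} gives
\[
T_{n-j}=(-1)^nw_n\Big(\frac nA\Big)^{\frac k2+1}\Big(-\frac An\Big)^j\Big(\frac{\fc\,e^\beta}{1+u}\bar X+o(1)\Big).
\]
By Lemma \ref{lem:graph}, the formal series $\log\cZ(-Ax/n)=L^2\sum_{m\ge2}\fp_{m,L}(-Ax/n)^m$ converges coefficientwise to $\beta x^2$. Hence $a_j(-A/n)^j$ converges to the $j$-th coefficient of $e^{-\beta x^2}$. These coefficients add up to $e^{-\beta}$, and the first claim follows by dominated convergence.

The second claim follows from \eqref{e:ibp} by induction on $k$. Indeed, $R_n[-\lambda\Psi]=-R_{n-1}[\Psi]$ and $w_{n-1}(n/A)^{k/2+1}=W_n$, while the terms with $S_L^{k-2}$ contribute $O(W_n/n)$.
\end{proof}

\subsection{Proof of the main theorems}
We take $\ell=K_2N$ and $L=4k^2\ell$, with $K_2$ a large fixed integer.

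\begin{proof}[Proof of Theorem \ref{th:coef}]
If $K_2$ is large, Lemma \ref{lem:graph} shows that passing to $\T_L$ changes $\la F_N^k,f\ra/N!$ and $\fp_N$ by $o(w_N)$. The first claim is then Theorem \ref{th:torus} at $\lambda=0$, combined with Lemma \ref{lem:X}. For the second take $X=V$, so that $\Psi=-L^{-2}(\log\cZ)'$ and $\bar X\to A$. Theorem \ref{th:torus} gives
\[
-N\fp_{N,L}=(-1)^{N-1}w_{N-1}(N/A)^2\big(\fc A+o(1)\big),
\]
which is the stated formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Write $R_N=R_N^{\nu,k}$, $u_N=\lambda N/A$ and
\[
E_N=\frac{(-1)^NR_N}{W_N}-\frac{\fc\,\cQ_k}{1+u_N}.
\]
We must show that $(1+u_N)\|E_N\|_*\to0$ uniformly in $\lambda$ and $\nu$.

\textbf{Step 1. The range $\frac12\le u_N\le3$.}
Here $\lambda^{-N}\le(2e)^Nw_N$, and $n!\lambda^n\le(3A)^n$ for $n\le N$. By Proposition \ref{pr:loc} and Lemma \ref{lem:graph},
\[
\big|\la R_N,f\ra-R_N[S_L^k(\cdot\,;f')](\lambda)\big|
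\lesssim(2e)^Nw_N\Big(e^{-\ell/40}+e^{-\ell/4}\sum_{n<N}B^{n+1}(3A)^n\Big).
\]
This is $o(w_N)$ if $K_2$ is large. Theorem \ref{th:torus} and Lemma \ref{lem:X} give $\|E_N\|_*\to0$ uniformly in this range.

\textbf{Step 2. The other values of $u_N$.}
Let $t_n=\lambda W_{n+1}/W_n=u_{n+1}(1+1/n)^{k/2}$. The identity $R_n=F_n^k/n!+\lambda R_{n+1}$ reads
\[
E_n+t_nE_{n+1}=\Big(\frac{(-1)^nF_n^k}{n!\,W_n}-\fc\,\cQ_k\Big)+\Big(\frac{u_n}{1+u_n}-\frac{t_n}{1+u_{n+1}}\Big)\fc\,\cQ_k .
\]
The last bracket is $O(1/n)$ uniformly in $\lambda$. By Theorem \ref{th:coef} there is a sequence $\rho_n\downarrow0$, independent of $\lambda$ and $\nu$, with
\begin{equation}\label{e:rec}
\|E_n+t_nE_{n+1}\|_*\le\rho_n\qquad(n\ge1).
\end{equation}

Suppose that $u_N<\frac12$, and let $N'$ be the first index with $u_{N'}\ge\frac12$. For large $N$ we have $t_n\le\frac34$ whenever $N\le n<N'$. So \eqref{e:rec} gives $\|E_N\|_*\le4\rho_N+\|E_{N'}\|_*$, and this tends to $0$ by Step 1.

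Suppose that $u_N>3$, and let $N'=\lceil2A/\lambda\rceil$, so that $1\le N'<2N/3+1$. For fixed $n\ge1$ and $\lambda_0>0$, \eqref{e:defR} and Corollary \ref{cor:mom} give
\begin{equation}\label{e:fixed}
\|R_n\|_*\lesssim_{n,\lambda_0}\lambda^{-n}\log^k(2+\lambda)+\lambda^{-1}\qquad(\lambda\ge\lambda_0).
\end{equation}
Hence $\|E_{N'}\|_*$ is bounded uniformly in $\lambda$ and $\nu$: we use Step 1 for small $\lambda$, and \eqref{e:fixed} otherwise. For $n\ge N'$ we have $t_n\ge u_{n+1}\ge2$, so \eqref{e:rec} gives
\[
2\|E_{n+1}\|_*\le u_{n+1}\|E_{n+1}\|_*\le\rho_n+\|E_n\|_* .
\]
Iterating from $N'$ to $N$, we obtain
\[
u_N\|E_N\|_*\lesssim2^{-N/3}+\sum_{n=1}^{N-1}2^{n-N}\rho_n\to0 .
\]
This proves \eqref{e:main}, and hence \eqref{e:bound} for $N$ at least some $N_0$. For $N<N_0$ and $\lambda\ge1$ the stated bounds follow from \eqref{e:fixed}. For $N<N_0$ and $\lambda\le1$ they follow from $R_N=\sum_{N\le n<N_0}\lambda^{n-N}F_n^k/n!+\lambda^{N_0-N}R_{N_0}$.
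\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:opt}]
For fixed $N$ the error has an asymptotic series in $\lambda$, which is nonzero by Theorem \ref{th:coef}. It is therefore bounded below by a power of $\lambda$, and only large $N$ matter. For these, Theorem \ref{th:main} shows that the error is
\[
\frac{\lambda^NW_N}{1+u_N}\big(\fc\,|\la\cQ_k,\varphi\ra|+o(1)\big).
\]
Consecutive values of the first factor have ratio $u_N(1+O(1/N))$, so it is smallest at $N=A/\lambda+O(1)$. Stirling's formula gives the result.
\end{proof}

\section{Proof of the estimates on the torus}\label{s:laplace}

\subsection{Concentration of the interaction}
Let $H^1=H^1(\T_L)$, the Cameron--Martin space of $\phi$. The embeddings $H^1\subset L^r$ for $2\le r<\infty$ are uniform in $L$. For $1\le m\le4$ define
\[
\sn_m(\phi)=\sup_{\|h_i\|\le1}|\Wick{\phi^m}(h_1\cdots h_{4-m})|,\qquad\sz\phi=\max_m\sn_m(\phi)^{1/m}.
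\]
In particular $\sn_4=4|V|$. We work on the set of fields whose mollified Wick powers converge in these norms along a fixed, rapidly decreasing sequence of scales. This Borel set has full measure, and it is invariant under translations, sign change and shifts by $H^1$. On it the binomial formula for $\Wick{(\phi+h)^m}$ holds for all $h\in H^1$. Hence
\begin{equation}\label{e:tri}
\sz{\phi+h}\lesssim\sz\phi+\|h\| .
\end{equation}

The stationary field $v=C_L*\Wick{\phi^m}$ satisfies $\E[v(x)^2+|\nabla v(x)|^2]=m!\int C_L^{m+1}\lesssim1$. Thus $\E\sn_3^2\lesssim L^2$, and hypercontractivity gives $\E\|v\|_{W^{1,6}}^6\lesssim L^2$. Products of two or three elements of the unit ball of $H^1$ are bounded in $W^{1,6/5}$, by H\"older's inequality. Since $\Wick{\phi^m}(h)=\int(vh+\nabla v\cdot\nabla h)$, we get $\E\sn_1+\E\sn_2\lesssim L^{1/3}$. Also $\E\sn_4^2\lesssim L^2$. Consequently there is a compact set $\cA\subset H^{-1}(\T_L)$ of probability at least $\frac12$ on which
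\begin{equation}\label{e:A}
\sn_1+\sn_2\lesssim L^{1/3},\qquad\sn_3+\sn_4\lesssim L,\qquad\text{and so}\quad\sz{\,\cdot\,}\lesssim L^{1/3}.
\end{equation}
Replacing $\cA$ by its orbit, we may assume that it is invariant under translations and sign change. Let
\[
d(\phi)=\inf\{\|h\|:\ \phi-h\in\cA\}.
\]
The infimum is attained when it is finite. The Gaussian isoperimetric inequality \cite{Bor} gives
\begin{equation}\label{e:borell}
\bP(d>r)\le e^{-r^2/2}\qquad(r\ge0).
\end{equation}
For $\phi_0\in\cA$ and $h\in H^1$, \eqref{e:A} gives
\begin{equation}\label{e:Vexp}
\Big|V(\phi_0+h)-\frac14\int h^4\Big|\lesssim L+L\|h\|+L^{1/3}\|h\|^3 .
\end{equation}
Since $L^{1/3}d^3\le Ld+d^4$, it follows that
\begin{equation}\label{e:Vd}
|V|\lesssim L+Ld+d^4,\qquad-V\lesssim L+Ld+L^{1/3}d^3 .
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:crude}]
The moment bound follows from \eqref{e:borell} and \eqref{e:Vd}, and $\cZ\ge1$ by Jensen's inequality. Let $\lambda\le s/L$. On $\{d\le L^{3/5}\}$, \eqref{e:Vd} gives $-\lambda V\le K(1+d)+d^2/4$ for large $L$. This event thus contributes $O(1)$ to $\cZ(\lambda)$. For the complement we use the classical stability bound $\log\cZ(1)\lesssim L^2$, see \cite{GRS}. By Jensen's inequality $\cZ(2\lambda)\le\cZ(1)^{2\lambda}\le e^{KL}$. By Cauchy--Schwarz and \eqref{e:borell}, the complement contributes at most $\exp(KL-L^{6/5}/4)$.
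\end{proof}

\subsection{Laplace's method}

\begin{proof}[Proof of Proposition \ref{pr:laplace}]
Put $g=A/n$ and $\Lambda_n=(n/g)^ne^{-2n}$. By Stirling's formula $\Lambda_n\sim n!\,w_n/(2\pi n)$. To treat both assertions at once, let either $\hat X=g^{k/2+1}X$, or $\hat X=\bar X=1$. Then $\|\hat X\|_{L^2(\bP)}\lesssim1$ by Lemma \ref{lem:X}. Set $\Upsilon=\hat XV^ne_n(\lambda V)$. By \eqref{e:taylor} and the definition of $\fc$, we must prove
\begin{equation}\label{e:goal}
\E\Upsilon=\frac{2L^2\Lambda_n}g\Big(\frac\gamma{2\pi\sqrt{\mathcal D}}\,\frac{e^\beta}{1+u}\,\bar X+o(1)\Big).
\end{equation}

The relevant fields are close to $\pm g^{-1/2}q_z$ for some $z$. To select the sign and the position, define
\[
\Pi(\phi)=\frac{\exp\big(g^{-1/2}\phi(q^3)\big)}{\int_{\T_L}2\cosh\big(g^{-1/2}\phi(q_z^3)\big)\dif z}.
\]
Then $\sum_\pm\int\Pi(\pm\tau_z\phi)\dif z=1$. Hence
\begin{equation}\label{e:pu}
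\E H=2L^2\,\E[H\Pi]
\end{equation}
for every integrable $H$ that is invariant under translations and sign change. In particular this holds for $H=\Upsilon$. Let
\[
\cU=\{\eta:\ \sqrt g\,\sz\eta\le\delta\}.
\]
Steps 1--3 are valid for every small $\delta>0$, and we fix $\delta$ in Step 4.

\textbf{Step 1. Fields far from the instanton.}
We claim that
\begin{equation}\label{e:far}
\E\big[|\Upsilon|\,\Pi\,\one\{\phi-g^{-1/2}q\notin\cU\}\big]\lesssim e^{-cn}\Lambda_n .
\end{equation}
Consider the invariant event $\cE=\{d>K_0\sqrt n\}\cup\{|\hat X|>n^{k+2}\}$. By \eqref{e:borell} and hypercontractivity, $\bP(\cE)\lesssim e^{-K_0^2n/2}+e^{-cn^2}$. H\"older's inequality and Lemma \ref{lem:crude} give $\E[|\Upsilon|\one_\cE]\lesssim(Kn^2)^n\bP(\cE)^{1/4}$. We fix $K_0$ so large that this is $\lesssim e^{-n}\Lambda_n$. By \eqref{e:pu}, the event $\cE$ may be removed from \eqref{e:far}.

Outside $\cE$ write $\phi=\phi_0+g^{-1/2}h$, with $\phi_0\in\cA$ and $\|h\|=\sqrt g\,d\lesssim1$. By \eqref{e:Vexp},
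\[
V=\frac ng\Big(\frac1{4A}\int h^4+O(n^{-1/6})\Big).
\]
In particular $e_n(\lambda V)\le e^{o(n)}$. By \eqref{e:A}, $g^{-1/2}\phi(q_z^3)=g^{-1}\int hq_z^3+O(n^{5/6})$ uniformly in $z$. The map $z\mapsto\int hq_z^3$ has a bounded Lipschitz constant. Restricting the denominator of $\Pi$ to a ball of radius $1/n$ around a maximum point of $|\int hq_z^3|$, we find
\[
\Pi\le e^{-n\Gamma(h)/A+o(n)},\qquad\Gamma(h)=\max_z\Big|\int hq_z^3\Big|-\int hq^3\ \ge0 .
\]
Since $d^2/2=n\|h\|^2/(2A)$, these bounds combine to
\[
|\Upsilon|\,\Pi\le e^{o(n)}\Lambda_n\big(\Theta(h)+o(1)\big)^ne^{d^2/2},
\]
where
\begin{equation}\label{e:Theta}
\Theta(h)=\frac{\int h^4}{4A}\exp\Big(2-\frac{\|h\|^2}{2A}-\frac{\Gamma(h)}A\Big).
\end{equation}
If $\phi-g^{-1/2}q\notin\cU$, then \eqref{e:tri} and \eqref{e:A} give $\|h-q\|\ge c\delta$ for large $n$. Lemma \ref{lem:var} then shows that $\Theta(h)\le1-c'$, with $c'>0$ depending only on $\delta$. Finally, \eqref{e:borell} gives $\E[e^{d^2/2};\,d\le K_0\sqrt n]\le1+K_0^2n/2$. This proves \eqref{e:far}.

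\textbf{Step 2. Shifting the field.}
Substitute $\phi=g^{-1/2}q+\eta$. Then $gV(\phi)=n+U$, where $U=U_0+\dots+U_4$, the constant $U_0$ tends to $0$ by \eqref{e:q}, and
\[
U_1=g^{-1/2}\eta(q^3),\qquad U_2=\tfrac32\Wick{\eta^2}(q^2),\qquad U_3=g^{1/2}\Wick{\eta^3}(q),\qquad U_4=gV(\eta).
\]
By \eqref{e:q}, the Cameron--Martin density is $\exp(-2n-U_1-U_*)$, where $U_*$ is a Gaussian variable whose mean and variance tend to $0$. Moreover $\Pi(\phi)=1/(gJ)$, with
\[
J=\frac1g\sum_\pm\int_{\T_L}e^{(\pm\psi(z)-\psi(0))/g}\dif z,\qquad\psi(z)=\int qq_z^3+\sqrt g\,\eta(q_z^3).
\]
Therefore, with $\eta$ now a free field,
\begin{equation}\label{e:near}
\E\big[\Upsilon\,\Pi\,\one\{\phi-g^{-1/2}q\in\cU\}\big]
=\frac{\Lambda_n}g\,\E\Big[\Xi\;\hat X(g^{-1/2}q+\eta)\;e_n\Big(\frac\lambda g(n+U)\Big)\Big],
\end{equation}
where
\[
\Xi=\one_\cU\,(1+U/n)^n\,e^{-U_1-U_*}J^{-1}.
\]
On $\cU$ we have $|U_j|\lesssim\delta n$ for $1\le j\le4$. For small $\delta$ it follows that $n+U>0$, so the last factor in \eqref{e:near} lies in $(0,1]$. Define
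\[
\zeta_0=\frac{\eta(q^3)}{\sqrt{4A}},\qquad\zeta_i=\frac{\eta(3q^2\partial_iq)}{\sqrt\gamma}\quad(i=1,2),\qquad\zeta=(\zeta_1,\zeta_2).
\]
Then $U_1^2=4n\zeta_0^2$ and $\nabla\psi(0)=-\sqrt{g\gamma}\,\zeta$. Let $b(z)=\int_{\R^2}Q\,(\tau_zQ)^3$. The derivatives of $q_z^3$ of order at most two are sums of products of three functions bounded in $H^1$. Hence
\begin{equation}\label{e:psi}
\|\psi-b\|_{C^2([-L/2,L/2]^2)}\lesssim e^{-cL}+\sqrt g\,\sn_1(\eta).
\end{equation}

\textbf{Step 3. The limit in law.}
The moment bounds preceding \eqref{e:A} show that $\sqrt g\,\sz\eta\to0$ in probability. Thus $\bP(\cU)\to1$, and the right side of \eqref{e:psi} tends to $0$ in probability. By \eqref{e:b} there are $r_0,c>0$ for which the following holds with probability tending to one: $\nabla^2\psi\le-\gamma/2$ on $B(0,r_0)$, $\psi\le\psi(0)-c$ outside this ball, and $-\psi\le\psi(0)-c$ everywhere. The last two regions contribute at most $2g^{-1}L^2e^{-c/g}$ to $J$. In the ball substitute $z=\sqrt g\,y$. Since $\zeta$ is tight, dominated convergence shows that $J$ differs from
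\begin{equation}\label{e:J}
\int_{\R^2}e^{-\sqrt\gamma\,\zeta\cdot y-\gamma|y|^2/2}\dif y=\frac{2\pi}\gamma e^{|\zeta|^2/2}
\end{equation}
by a term tending to $0$ in probability.

The covariance of $\sqrt3\,q\eta$ is the operator $\cK_L=3qC_Lq$ on $L^2(\R^2)$. It converges to $\cK$ in Hilbert--Schmidt norm, so $\cK_L^{1/2}\to\cK^{1/2}$ in operator norm. After enlarging the Gaussian space we can write $\sqrt3\,q\eta=\cK_L^{1/2}\omega$, with $\omega$ a white noise on $\R^2$. Then $U_2=\frac12\Wick{\la\omega,\cK_L\omega\ra}$. Let $\omega_j$ be the coordinates of $\omega$ in an orthonormal eigenbasis of $\cK$ that starts with positive multiples of $Q^2$, $Q\partial_1Q$ and $Q\partial_2Q$. We obtain
\begin{equation}\label{e:quad}
U_2-\frac12\sum_{j\ge0}\sigma_j(\omega_j^2-1)\to0,\qquad\zeta_j-\omega_j\to0\quad(j=0,1,2)\qquad\text{in }L^2(\bP).
\end{equation}

The $m$-th cumulant of $U_4$ is $(-g)^mm!\,L^2\fp_{m,L}$. By Lemma \ref{lem:graph}, $U_4$ converges in law to a centred Gaussian variable $\mathsf N$ of variance $2\beta$. For vectors of multiple Wiener integrals of fixed orders with convergent covariances, Gaussian convergence of the components implies joint Gaussian convergence \cite{PT}. As $U_4$ lies in the fourth chaos, it is asymptotically independent of any finite number of the $\omega_j$. Since $\sum\sigma_j^2<\infty$, this extends to the series in \eqref{e:quad}. Finally $U_3\to0$ in $L^2(\bP)$, and so
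\[
n\log(1+U/n)-U_1-(U_2+U_4-2\zeta_0^2)\to0
\]
in probability. Together with \eqref{e:J}, this shows that $\Xi$ converges in law to
\[
\Xi_\infty=\frac\gamma{2\pi}\exp\Big(\frac12\sum_{j\ge0}\sigma_j(\omega_j^2-1)-2\omega_0^2-\frac12(\omega_1^2+\omega_2^2)+\mathsf N\Big),
\]
with $\mathsf N$ independent of $\omega$. In $\E\Xi_\infty$ the mode $j=0$ gives the factor $(2e^3)^{-1/2}$, each of $j=1,2$ gives $e^{-1/2}$, and $j\ge3$ gives $((1-\sigma_j)e^{\sigma_j})^{-1/2}$. Thus
\begin{equation}\label{e:limit}
\E\Xi_\infty=\frac{\gamma\,e^\beta}{2\pi\sqrt{\mathcal D}}.
\end{equation}

\textbf{Step 4. Uniform integrability.}
We show that for small $\delta$ the variables $\Xi$ are bounded in $L^r(\bP)$ for some $r>1$. On $\cU$, \eqref{e:psi} and \eqref{e:b} give $\nabla^2\psi\ge-2\gamma$. With $z_*=-\frac12\sqrt{g/\gamma}\,\zeta$, which is $O(\delta)$, we get
\[
\psi(z)-\psi(0)\ge-\sqrt{g\gamma}\,\zeta\cdot z-\gamma|z|^2=\tfrac14g|\zeta|^2-\gamma|z-z_*|^2 .
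\]
Integration over $B(z_*,\sqrt g)$ yields $J\gtrsim e^{|\zeta|^2/4}$. Next we use $\log(1+x)\le x-\frac38x^2$ for small $|x|$, and $U^2\ge U_1^2-2|U_1||U-U_1|$. On $\cU$ these give
\[
n\log(1+U/n)-U_1\le(U-U_1)-\tfrac32\zeta_0^2+K\delta|U-U_1| .
\]
Therefore
\begin{equation}\label{e:ui}
\Xi\lesssim e^{U_2-\frac32\zeta_0^2-\frac14|\zeta|^2}\cdot e^{K\delta|U_2|+|U_*|}\cdot\one_\cU\,e^{2|U_3|+2|U_4|}.
\end{equation}

By \eqref{e:quad}, the first exponent equals $\frac12\sum_j\sigma_j'(\omega_j^2-1)$ plus a constant, plus a polynomial of degree two that tends to $0$ in $L^2(\bP)$. Here $\sigma_0'=0$, $\sigma_1'=\sigma_2'=\frac12$ and $\sigma_j'=\sigma_j$ for $j\ge3$. Since $\sup\sigma_j'<1$, the first factor is bounded in $L^{r_1}(\bP)$ for large $n$, with some $r_1>1$ independent of $\delta$.

Given $s<\infty$, the second factor is bounded in $L^s(\bP)$ if $\delta$ is small. For the third factor, hypercontractivity, \eqref{e:borell} and \eqref{e:Vd} give
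\[
\bP(|U_3|>t)\lesssim e^{-c(nt^2)^{1/3}},\qquad\bP(|U_4|>t)\lesssim e^{-ct^2}+e^{-c\sqrt{nt}} .
\]
On $\cU$ only values $t\lesssim\delta n$ occur. For these, both $(nt^2)^{1/3}$ and $\sqrt{nt}$ are $\gtrsim\delta^{-1/3}t$. So the third factor is also bounded in $L^s(\bP)$ if $\delta$ is small. We take $s$ large, fix $\delta$ accordingly, and apply H\"older's inequality to \eqref{e:ui}.

It follows that $\E\Xi\to\E\Xi_\infty$. By Lemma \ref{lem:X} and hypercontractivity, $\hat X(g^{-1/2}q+\eta)-\bar X\to0$ in every $L^s(\bP)$. The last factor in \eqref{e:near} is bounded on $\cU$ and converges to $1/(1+u)$ in probability. Now \eqref{e:pu}, \eqref{e:far}, \eqref{e:near} and \eqref{e:limit} give \eqref{e:goal}.
\end{proof}

\appendix
\section{The ground state}\label{s:app}

We use the following classical facts.
\begin{enumerate}
\item[(i)] The equation $-\Delta Q+Q=Q^3$ has a unique positive radial solution in $H^1(\R^2)$ \cite{Kwo}. It is smooth and decays exponentially together with its derivatives, and $\|Q\|^2=\int Q^4=4A$.
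\item[(ii)] Every $h\in H^1(\R^2)$ satisfies $\int h^4\le\|h\|^4/(4A)$. If $\|h_n\|^2\to4A$ and $\int h_n^4\to4A$, then $\inf_{\pm,z}\|h_n\mp\tau_zQ\|\to0$ \cite{Lio,Kwo}.
\item[(iii)] The operator $1-\Delta-3Q^2$ has exactly one negative eigenvalue, and its kernel is spanned by $\partial_1Q$ and $\partial_2Q$ \cite{Wei,Kwo,CGNT}.
\end{enumerate}
From $CQ^3=Q$ and its derivatives we get $\cK Q^2=3Q^2$ and $\cK(Q\partial_iQ)=Q\partial_iQ$. By (iii) and the Birman--Schwinger principle, all other eigenvalues of $\cK$ are less than $1$.

The function $b(z)=\int Q\,(\tau_zQ)^3$ equals $\la Q,\tau_zQ\ra_{H^1}$, and $\gamma=\|\partial_1Q\|^2$. By radial symmetry and the Cauchy--Schwarz inequality,
\begin{equation}\label{e:b}
0<b(z)<b(0)=4A\quad(z\ne0),\qquad\lim_{|z|\to\infty}b(z)=0,\qquad\nabla^2b\ge\nabla^2b(0)=-\gamma I .
\end{equation}

\begin{lemma}\label{lem:var}
Let $\Theta$ be defined on $H^1(\T_L)$ by \eqref{e:Theta}. For every $\eps>0$,
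\[
\limsup_{L\to\infty}\ \sup_{\|h-q\|\ge\eps}\Theta(h)<1 .
\]
\end{lemma}

\begin{proof}
Suppose that $\liminf\Theta(h_L)\ge1$ along a sequence $L\to\infty$. We show that $\|h_L-q\|\to0$. There are a horizontal and a vertical strip of width one, each carrying at most a fraction $1/L$ of $\|h_L\|^2$. Multiply $h_L$ by a cutoff that equals $1$ outside these strips and vanishes on their central lines. The result $\tilde h_L$ satisfies $\|\tilde h_L-h_L\|\lesssim L^{-1/2}\|h_L\|$, and it can be viewed as an element of $H^1(\R^2)$ supported in a square of side $L$. With $s=\|h_L\|^2/(4A)$, fact (ii) gives
\[
\Theta(h_L)\le(1+o(1))\,s^2e^{2-2s}\,e^{-\Gamma(h_L)/A}.
\]
The function $s^2e^{2-2s}$ has its only maximum, equal to $1$, at $s=1$. Hence $\|h_L\|^2\to4A$, $\Gamma(h_L)\to0$ and $\int h_L^4\to4A$.

By (ii) there are signs $\epsilon_L$ and points $z_L$ with $\|\tilde h_L-\epsilon_L\tau_{z_L}Q\|\to0$ on the plane. Since $\tilde h_L$ vanishes outside the square, $z_L$ lies inside it, at a distance from the boundary that tends to infinity. Thus $\|h_L-\epsilon_Lq_{z_L}\|\to0$ on $\T_L$. Representing $z_L$ in $[-L/2,L/2]^2$, we obtain
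\[
\Gamma(h_L)\ge4A-\epsilon_Lb(z_L)+o(1).
\]
By \eqref{e:b}, $\epsilon_L=1$ for large $L$ and $z_L\to0$. Therefore $\|h_L-q\|\to0$.
\end{proof}

\begin{thebibliography}{DHYZ25}

\bibitem[BDW25]{BDW} R. Bauerschmidt, B. Dagallier, H. Weber. Holley--Stroock uniqueness method for the $\varphi^4_2$ dynamics. arXiv:2504.08606.

\bibitem[BW73]{BW} C. M. Bender, T. T. Wu. Anharmonic oscillator. II. A study of perturbation theory in large order. \emph{Phys. Rev. D} 7 (1973).

\bibitem[Bor75]{Bor} C. Borell. The Brunn--Minkowski inequality in Gauss space. \emph{Invent. Math.} 30 (1975).

\bibitem[BF84]{BF} A. Bovier, G. Felder. Skeleton inequalities and the asymptotic nature of perturbation theory for $\varphi^4$-theories in two and three dimensions. \emph{Comm. Math. Phys.} 93 (1984).

\bibitem[Bre83]{Bre} S. Breen. Leading large order asymptotics for $(\varphi^4)_2$ perturbation theory. \emph{Comm. Math. Phys.} 92 (1983), 179--194.

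\bibitem[BLZ77]{BLZ} E. Br\'ezin, J.-C. Le Guillou, J. Zinn-Justin. Perturbation theory at large order. I. The $\varphi^{2N}$ interaction. \emph{Phys. Rev. D} 15 (1977).

\bibitem[BP78]{BP} E. Br\'ezin, G. Parisi. Critical exponents and large-order behavior of perturbation theory. \emph{J. Stat. Phys.} 19 (1978).

\bibitem[CGNT07]{CGNT} S.-M. Chang, S. Gustafson, K. Nakanishi, T.-P. Tsai. Spectra of linearized operators for NLS solitary waves. \emph{SIAM J. Math. Anal.} 39 (2007).

\bibitem[DD03]{DD} G. Da Prato, A. Debussche. Strong solutions to the stochastic quantization equations. \emph{Ann. Probab.} 31 (2003).

\bibitem[Dim74]{Dim} J. Dimock. Asymptotic perturbation expansion in the $P(\varphi)_2$ quantum field theory. \emph{Comm. Math. Phys.} 35 (1974).

\bibitem[Din73]{Din} R. B. Dingle. \emph{Asymptotic Expansions: Their Derivation and Interpretation}. Academic Press, 1973.

\bibitem[DHYZ25]{DHYZ} P. Duch, M. Hairer, J. Yi, W. Zhao. Ergodicity of infinite volume $\Phi^4_3$ at high temperature. arXiv:2508.07776.

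\bibitem[EMS75]{EMS} J.-P. Eckmann, J. Magnen, R. S\'en\'eor. Decay properties and Borel summability for the Schwinger functions in $P(\Phi)_2$ theories. \emph{Comm. Math. Phys.} 39 (1975).

\bibitem[ER82]{ER} R. S. Ellis, J. S. Rosen. Laplace's method for Gaussian integrals with an application to statistical mechanics. \emph{Ann. Probab.} 10 (1982).

\bibitem[FR86]{FR} J. Feldman, V. Rivasseau. Existence of an instanton singularity in $\phi^4_3$ Euclidean field theory. \emph{Ann. Inst. H. Poincar\'e Phys. Th\'eor.} 44 (1986), 427--442.

\bibitem[Fin92]{Fin} H. Finner. A generalization of H\"older's inequality and some probability inequalities. \emph{Ann. Probab.} 20 (1992).

\bibitem[FK22]{FK} P. K. Friz, T. Klose. Precise Laplace asymptotics for singular stochastic PDEs: the case of 2D gPAM. \emph{J. Funct. Anal.} 283 (2022).

\bibitem[GST24]{GST} B. Gess, K. Seong, P. Tsatsoulis. Low temperature expansion for the Euclidean $\Phi^4_2$-measure. arXiv:2404.14539.

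\bibitem[GRS76]{GRS} F. Guerra, L. Rosen, B. Simon. Boundary conditions for the $P(\phi)_2$ Euclidean field theory. \emph{Ann. Inst. H. Poincar\'e Sect. A} 25 (1976).

\bibitem[HS80]{HS} E. Harrell, B. Simon. The mathematical theory of resonances whose widths are exponentially small. \emph{Duke Math. J.} 47 (1980).

\bibitem[Jaf65]{Jaf} A. Jaffe. Divergence of perturbation theory for bosons. \emph{Comm. Math. Phys.} 1 (1965), 127--149.

\bibitem[Kwo89]{Kwo} M. K. Kwong. Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\R^n$. \emph{Arch. Rational Mech. Anal.} 105 (1989).

\bibitem[Led90]{Led} M. Ledoux. A note on large deviations for Wiener chaos. In \emph{S\'eminaire de Probabilit\'es XXIV}, Springer, 1990.

\bibitem[Lio84]{Lio} P.-L. Lions. The concentration-compactness principle in the calculus of variations. The locally compact case, part 2. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 1 (1984).

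\bibitem[Lip77]{Lip} L. N. Lipatov. Divergence of the perturbation theory series and the quasiclassical theory. \emph{Sov. Phys. JETP} 45 (1977).

\bibitem[MR85]{MR} J. Magnen, V. Rivasseau. The Lipatov argument for $\phi^4_3$ perturbation theory. \emph{Comm. Math. Phys.} 102 (1985), 59--88.

\bibitem[MPR17]{MPR} E. M. Malatesta, G. Parisi, T. Rizzo. Two-loop corrections to large order behavior of $\varphi^4$ theory. \emph{Nuclear Phys. B} 922 (2017), 293--318. Equation numbers refer to arXiv:1704.04458.

\bibitem[MoW20]{MoW} A. Moinat, H. Weber. Space-time localisation for the dynamic $\Phi^4_3$ model. \emph{Comm. Pure Appl. Math.} 73 (2020).

\bibitem[MW17]{MW} J.-C. Mourrat, H. Weber. Global well-posedness of the dynamic $\Phi^4$ model in the plane. \emph{Ann. Probab.} 45 (2017).

\bibitem[PT05]{PT} G. Peccati, C. A. Tudor. Gaussian limits for vector-valued multiple stochastic integrals. In \emph{S\'eminaire de Probabilit\'es XXXVIII}, Springer, 2005.

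\bibitem[PQS07]{PQS} P. Pol\'a\v cik, P. Quittner, P. Souplet. Singularity and decay estimates in superlinear problems via Liouville-type theorems. Part II: Parabolic equations. \emph{Indiana Univ. Math. J.} 56 (2007).

\bibitem[Riv26]{Riv} V. Rivasseau. Multiscale loop vertex expansion for cumulants, the $\phi^4_2$ model. arXiv:2608.27188.

\bibitem[RW15]{RW} V. Rivasseau, Z. Wang. Corrected loop vertex expansion for $\Phi^4_2$ theory. \emph{J. Math. Phys.} 56 (2015).

\bibitem[SS24]{SS} K. Seong, P. Sosoe. Central limit theorem for the focusing $\Phi^4$-measure in the infinite volume limit. arXiv:2411.07840.

\bibitem[SSV18]{SSV} M. Serone, G. Spada, G. Villadoro. $\lambda\phi^4$ theory I: the symmetric phase beyond NNNNNNNNLO. arXiv:1805.05882.

\bibitem[SZZ23]{SZZ} H. Shen, R. Zhu, X. Zhu. An SPDE approach to perturbation theory of $\Phi^4_2$: asymptoticity and short distance behavior. \emph{Ann. Appl. Probab.} 33 (2023).

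\bibitem[Spe80]{Spe} T. Spencer. The Lipatov argument. \emph{Comm. Math. Phys.} 74 (1980).

\bibitem[Wei85]{Wei} M. I. Weinstein. Modulational stability of ground states of nonlinear Schr\"odinger equations. \emph{SIAM J. Math. Anal.} 16 (1985).

\end{thebibliography}

\end{document}
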